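# Continuity of the Ising and φ⁴ phase transitions without reflection positivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spontaneous magnetisation vanishes at criticality for finite-range, lattice-symmetric ferromagnetic Ising models on $\mathbb Z^d$ in every dimension $d\ge2$. We prove the same for the $\varphi^4$ model with any such interaction when $d\ge3$, and for the nearest-neighbour $\varphi^4$ model on $\mathbb Z^2$. The last case is Open Problem 1 of Gunaratnam, Panagiotis, Panis and Severo. The main new tool is a gluing inequality: spins that are each very likely to be positive act almost as a plus boundary condition, however many of them there are.

## 1. Introduction

Let $d\ge2$, let $|x|$ be the sup norm, and let $\Lambda_r=\{x\in\mathbb Z^d:|x|\le r\}$. Throughout, $J:\mathbb Z^d\to[0,\infty)$ has finite range $R$, satisfies $J(0)=0$ and $J(e_1)>0$, and is invariant under permutations and sign changes of the coordinates. Put $J_{xy}=\beta J(x-y)$. The model in a finite set $D$ with field $g$ has partition function
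$$Z_D(g)=\int\exp\Big(\sum_{\{x,y\}\subset D}J_{xy}\varphi_x\varphi_y+\sum_{x\in D}g_x\varphi_x\Big)\prod_{x\in D}d\rho(\varphi_x).$$
Here $\rho$ is uniform on $\{\pm1\}$ (Ising), or $d\rho\propto e^{-a_4t^4-a_2t^2}dt$ with $a_4>0$ and $a_2\in\mathbb R$ ($\varphi^4$). The plus state $\mu^+$ is obtained from a constant field $\eta$ by letting $D\uparrow\mathbb Z^d$ and then $\eta\downarrow0$. Set $m^*(\beta)=\mu^+(\varphi_0)$ and $\beta_c=\inf\{\beta:m^*(\beta)>0\}\in(0,\infty)$.

### Previous results

The identity $m^*(\beta_c)=0$ was known in three kinds of situation.

- **Exact solution.** Yang [Y] treated the nearest-neighbour Ising model on $\mathbb Z^2$.
- **Reflection positivity.** Aizenman and Fernández [AF] treated the nearest-neighbour Ising model for $d\ge4$. Aizenman, Duminil-Copin and Sidoravicius [ADS] treated reflection-positive interactions with a transient random walk. Gunaratnam, Panagiotis, Panis and Severo [GPPS] extended this to $\varphi^4$. A recent polynomial rate [P] also uses the infrared bound.
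- **Perturbative regimes with $d>4$**, such as sufficiently spread-out interactions [S, DMPS].

In [GPPS], the nearest-neighbour $\varphi^4$ model on $\mathbb Z^2$ is Open Problem 1, and the finite-range Ising model on $\mathbb Z^2$ is also recorded as open. The results above do not cover general finite-range interactions in higher dimensions either, for instance $J=\mathbf 1_{0<|x|\le3}$ on $\mathbb Z^3$.

### New results

**Theorem 1.** *We have $m^*(\beta_c)=0$ in each of the following cases.*

1. *The Ising model, for every $d\ge2$ and every $J$ as above.*
2. *The $\varphi^4$ model, for every $d\ge3$ and every $J$ as above.*
3. *The nearest-neighbour $\varphi^4$ model on $\mathbb Z^2$.*

It follows that $m^*$ is continuous at $\beta_c$ and that the critical Gibbs measure is unique (for $\varphi^4$, see [GPPS, Appendices A and C]). We do not treat $\varphi^4$ on $\mathbb Z^2$ beyond nearest neighbours.

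By a *ferromagnet* we mean any finite system of Ising or $\varphi^4$ spins with nonnegative pair couplings.

**Theorem 2 (wired gluing).** *Consider a ferromagnet in a nonnegative field, a site $o$, a set $A$ of Ising sites, and an integer $N\ge2$. For $P\subset A$ put $m^P=\langle\varphi_o\mid\varphi=+1\text{ on }P\rangle$. There is a random set $P\subset A$ such that*
$$\mathbb P(a\notin P)\le N\langle\mathbf 1_{\varphi_a=-1}\rangle\quad(a\in A),\qquad\langle\varphi_o\rangle\ge(1-2/N)\,\mathbb E\,m^P .$$
*In particular, if $\langle\mathbf 1_{\varphi_a=-1}\rangle\le\varepsilon<1$ for all $a\in A$, then $\langle\varphi_o\rangle\ge(1-4\sqrt\varepsilon)\,m^A$.*

Kozma and Nitzan [KN] reduced $\theta(p_c)=0$ for percolation to the inequality $\mathbb P(o\leftrightarrow b)\ge\mathbb P(o\leftrightarrow A)\min_{a\in A}\mathbb P(a\leftrightarrow b)$. That inequality has since been proved (see [G]) and extended to random-cluster measures [JLS]. It compares events under a single measure. Theorem 2 compares two different boundary conditions, which is what the continuity problem requires.

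### Strategy

We assume $m^*(\beta)>0$ and show that $m^*(\beta')>0$ for some $\beta'<\beta$. This proves Theorem 1.

Theorem 2 lets us move and rescale a source of magnetisation inside a domain with free boundary, at an arbitrarily small relative loss per step (§4). Free two-point functions in a box of size $n$ are therefore at least $n^{-o(1)}$. Sections 5–8 turn this into finite-size criteria, which are open conditions in $\beta$.

## 2. Tools

Constants $c,C$ may depend on the model and on $\beta$. Put $J_0=\beta J(e_1)$, $|J|=\sum_yJ_{0y}$ and $H=1+|J|$. A field is *admissible* if its values lie in $[0,H]$. A *lattice path* has nearest-neighbour steps, and a *$J$-path* has steps with $J_{xy}>0$.

### 2.1 Correlation inequalities

Write $m_x(g)$ for the magnetisation of a ferromagnet in the field $g$. We use the Griffiths and FKG inequalities freely. We also use the Lee–Yang theorem [SG], which says that the partition function is nonzero when all fields have positive real part. Finally we use the Ginibre inequality in the form of [L]:
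$$\langle\varphi_x\varphi_y\rangle_h-\langle\varphi_x\varphi_y\rangle_g\ge|m_x(h)m_y(g)-m_x(g)m_y(h)|\qquad(|g|\le h).\tag{1}$$

The next lemma is an instance of the four-copy method of [EMN].

**Lemma 3.** *If $|g|\le h$ and $k\ge0$, then*
$$m_o(h+k)-m_o(h-k)\le m_o(g+k)-m_o(g-k).$$

*Proof.* Take independent copies $\varphi^1,\dots,\varphi^4$ with fields $k+h,\ k-h,\ k+g,\ k-g$. Let $2\psi^1,\dots,2\psi^4$ be their signed sums, with signs $(++++)$, $(+-+-)$, $(+--+)$, $(--++)$. This change of variables is orthogonal, so the pair interaction remains ferromagnetic. The field term becomes $2k\psi^1+(h+g)\psi^2+(h-g)\psi^3$, with nonnegative coefficients.

All single-site moments of $(\psi^1,\dots,\psi^4)$ are nonnegative. Indeed, for $\varphi^4$ the density is $\exp(6a_4\psi^1\psi^2\psi^3\psi^4)$ times a function that is even in each variable, and the Ising case is a limit of this one. Expanding the exponential gives $\langle\psi^4_o\rangle\ge0$. Since $m_o$ is odd, this is the claim. ∎

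Taking $k$ infinitesimal gives
$$\operatorname{Cov}_h(\varphi_x,\varphi_y)\le\operatorname{Cov}_g(\varphi_x,\varphi_y)\qquad(|g|\le h).\tag{2}$$
This contains the GHS inequality: all second derivatives of $m_o$ are nonpositive on nonnegative fields.

### 2.2 The effective coupling of two fields

For $h,k\ge0$, restricted to $D$, define
$$\lambda_D(h,k)=\tfrac12\log\frac{Z_D(h+k)}{Z_D(h-k)},\qquad\tau_D(h,k)=\tanh\lambda_D(h,k).$$
Then $\tau_D$ is the correlation of two extra Ising spins attached to $D$ by the couplings $h$ and $k$. Equivalently, $\tau_D=\langle\sigma\rangle$ in the system $\mathcal S(D,h,k)$, which has external field $k$ and one extra Ising spin $\sigma$, the *probe*, attached by $h$.

**(P1)** $\lambda_D(h,k)$ is symmetric, and nondecreasing in $D$, $h$, $k$ and the couplings. For disjoint $D_i\subset D$ we have $\lambda_D\ge\sum_i\lambda_{D_i}$. This follows from Griffiths' inequality.

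**(P2)** All second derivatives of $\lambda$ and $\tau$ in $k$ are nonpositive, by (2). Hence both are subadditive in $k$, and multiplying $k$ by $s\le1$ multiplies them by at least $s$. Also $\lambda_D(h,k)\le\sum_{x,y}h_xk_y\langle\varphi_x\varphi_y\rangle_D$, where $\langle\cdot\rangle_D$ has zero field.

**(P3)** Let $k=\sum_{i\in I}k_i$ with $k_i\ge0$. Let $I'\subset I$ be random, with $\mathbb P(i\notin I')\le\varepsilon$ for each $i$. Then
$$\mathbb E\,\tau_D\Big(h,\sum_{i\in I'}k_i\Big)\ge(1-\varepsilon)\tau_D(h,k),$$
and likewise for $\lambda$. To see this, add the $k_i$ in a fixed order and call the increments $\alpha_i$. By (P2), the value for $I'$ is at least $\sum_{i\in I'}\alpha_i$.

**(P4)** The function $s\mapsto\tau_D(h,sk)$ is holomorphic with nonnegative real part on $\{\Re s>0\}$. Indeed, put a field $z$ on the probe. By the Lee–Yang and Hurwitz theorems, the partition function is nonzero for $z=0$ and for $\Re z>0$. So $\tau$ is holomorphic and $\cosh z+\tau\sinh z\ne0$. Thus $\tau$ omits the open left half-plane, except possibly $-1$, which the open mapping theorem excludes.

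### 2.3 The random-cluster representation

Given $\varphi$, open each edge $xy$ independently with probability $1-e^{-2J_{xy}(\varphi_x\varphi_y)_+}$. Call the result $\omega$. We use three standard facts.

**(F1)** Condition on $|\varphi|$ in a set $W$ and on the states of some edges inside $W$. What remains is a ferromagnet, in which each resulting cluster in $W$ is one Ising spin.

**(F2)** In zero field, $\langle\varphi_x\varphi_y\rangle=\mathbb E[|\varphi_x\varphi_y|\mathbf 1_{x\leftrightarrow y}]$, and the law of $(|\varphi|,\omega)$ is stochastically increasing in the couplings.

For the monotonicity, note that the logarithm of an Ising partition function has nonnegative first and second derivatives in the couplings. So Holley's criterion applies to $|\varphi|$, and given $|\varphi|$ the configuration $\omega$ is an FK-Ising model. In particular, the configurations in disjoint regions dominate independent free ones. Splitting an Ising site in two counts as lowering an infinite coupling.

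**(F3)** Suppose that for some $c>0$ there are arbitrarily distant $x,y$ with $\mathbb P_D(x\leftrightarrow y)\ge c$ in some finite $D$. Then $m^*>0$.

Indeed, by (F2) each $|\varphi_x|$ dominates its law under $\rho$, so $\mu^+(\varphi_x\varphi_y)\ge c'$. Since $\mu^+$ is mixing, $\mu^+(\varphi_x\varphi_y)\to(m^*)^2$.

### 2.4 Three estimates

We use the theorem that the free and plus infinite-volume states agree on even functions at every $\beta$. It is due to Raoufi [R] for Ising and to [GPPS, Theorem 1.1] for $\varphi^4$.

**Lemma 4.** *Let $f$ be bounded, local, even under $\varphi\mapsto-\varphi$, and $\mu^+$-almost everywhere continuous. Its mean in $\mathcal S(D,h,k)$, with $h,k$ admissible, tends to $\mu^+(f)$ uniformly as the distance from its support to $D^c\cup\operatorname{supp}h\cup\operatorname{supp}k$ tends to infinity.*

*Proof.* By Griffiths' inequality, all moments are bounded by those of the infinite-volume state with field $2H$, which is regular [GPPS, Appendix D]. Every limit point is therefore a tempered zero-field Gibbs measure. Its even moments are at least those of the free state, and at most those of $\mu^+$ by Ginibre's inequality. So they equal those of $\mu^+$, and they determine the law up to a global sign. ∎

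Let $\bar m(t)$ be the mean of a single spin in the field $t$. Since $\bar m(t)=o(t)$, we can fix $K\ge1$ with $\bar m(4H+K|J|)\le K/2$. For $U\subset D$, define the *wall field* on $U$ by
$$w^U_x=\sum_{y\in D\setminus U}J_{xy}.$$

**Lemma 5.**

(i) *Take couplings $0\le J'_{xy}\le J_{xy}$ in $D$, set to zero outside $D$, and a field with $0\le g_x\le4H+K\sum_y(J_{xy}-J'_{xy})$. Then all magnetisations are at most $K/2$.*

(ii) *Let $U\subset U'\subset D$, with no coupling between $U$ and $D\setminus U'$. If $h,k$ are admissible and $h$ is supported in $U$, then*
$$\tau_{U'}(h,k+Kw^{U'})\le\tau_U(h,k+\tfrac K2w^U).$$

*Proof.* GHS gives
$$\operatorname{Cov}(\varphi_o,\varphi_x\varphi_y)\le m_y\operatorname{Cov}(\varphi_o,\varphi_x)+m_x\operatorname{Cov}(\varphi_o,\varphi_y).$$
So no magnetisation decreases if we lower a coupling $xy$ by $ds$ and add the field $K'ds$ at both endpoints, provided $K'\ge m_x,m_y$.

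For (i), use couplings $tJ'$ and fields $g_x+(1-t)K\sum_yJ'_{xy}$. At $t=0$ all magnetisations are at most $K/2$. They are nonincreasing in $t$ as long as they are at most $K$, so the bound persists up to $t=1$.

For (ii), remove the couplings between $U$ and $U'\setminus U$ in this way, with $K'=K/2$. Part (i) applies along the way, because fixing the probe to $+1$ only raises magnetisations. ∎

Part (i) bounds exponential moments of the spins uniformly. Part (ii) with $U'=D$, together with (P2), gives for admissible fields
$$\lambda_D(h,k)\le K\lambda_U(h,w^U)\qquad\text{if }\operatorname{supp}h\subset U\text{ and }k=0\text{ on }U.\tag{3}$$

**Lemma 6.** *Consider $\mathcal S(D,h,k)$ with $h,k$ admissible, possibly with some couplings reduced by a factor of at most $2$. If $x,y\in D$ are nearest neighbours and $o\ne x$ is a site or the probe, then*
$$\operatorname{Cov}(\varphi_o,\varphi_x)\ge c\operatorname{Cov}(\varphi_o,\varphi_y).$$

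*Proof.* Let $X$ be the field exerted on $x$ by the other spins. Then $\operatorname{Cov}(\varphi_o,\varphi_x)=\operatorname{Cov}(\varphi_o,\bar m(k_x+X))$. Griffiths' inequality, GHS and Lemma 5(i) give, in turn,
$$\operatorname{Cov}(\varphi_o,\sinh X)\le\operatorname{Cov}(\varphi_o,e^X)\le\langle e^X\rangle\operatorname{Cov}(\varphi_o,X)\le C\operatorname{Cov}(\varphi_o,X).$$
The function $\nu(t)=\operatorname{Cov}(\varphi_o,\mathbf 1_{X>t})$ is nonnegative by FKG, and we have shown $\int\nu\cosh\le C\int\nu$. So half of the mass of $\nu$ lies in a fixed compact interval, on which $\bar m'(k_x+t)\ge c$. Hence
$$\operatorname{Cov}(\varphi_o,\varphi_x)\ge c\operatorname{Cov}(\varphi_o,X)\ge c'\operatorname{Cov}(\varphi_o,\varphi_y).\qquad∎$$

In zero field the conclusion also holds for $o=x$, since second moments are bounded above and below.

## 3. Proof of Theorem 2

We reveal spins in $N$ coupled copies of the system, in such a way that no revealed site is negative in two copies.

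Examine the sites of $A$ in order, starting from $P=\emptyset$. At the site $a$, let $p_i$ be the Gibbs probability that $\varphi_a=-1$, given the values assigned so far to copy $i$ on $P$.

- If $\sum_ip_i>1$, skip $a$.
- Otherwise add $a$ to $P$. Assign it the value $-1$ in copy $i$ with probability $p_i$, using disjoint events for different $i$, and $+1$ in the other copies.

For each copy, the Gibbs expectation of any observable given its assigned values is a martingale. So $\mathbb Ep_i=\langle\mathbf 1_{\varphi_a=-1}\rangle$, and Markov's inequality gives the bound on $\mathbb P(a\notin P)$.

At the end, the sets $M_1,\dots,M_N\subset P$ of negative sites are disjoint. For $M\subset P$, let $f(M)$ be the mean of $\varphi_o$ given $-1$ on $M$ and $+1$ on $P\setminus M$. Then $\mathbb Ef(M_i)=\langle\varphi_o\rangle$ and $f(\emptyset)=m^P$.

For disjoint $M,M'\subset P$, we have
$$f(\emptyset)-f(M')\le f(M)-f(M\cup M').$$
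This is the limit of Lemma 3 in which $k$ is infinite on $M'$, $h$ is infinite on $P\setminus M'$, and $g$ is obtained from $h$ by reversing its sign on $M$. Thus $f(\emptyset)-f(\cdot)$ is superadditive. Also $f\ge-f(\emptyset)$ by FKG and spin-flip symmetry. Therefore
$$\sum_i\big(f(\emptyset)-f(M_i)\big)\le f(\emptyset)-f\Big(\bigcup_iM_i\Big)\le2f(\emptyset).$$
Taking expectations proves the first assertion.

By GHS, the argument of (P3) applies to $P\mapsto m^P$ and gives $\mathbb Em^P\ge(1-N\varepsilon)m^A$. Choosing $N=\lceil\varepsilon^{-1/2}\rceil$ proves the second assertion. ∎

## 4. Propagation of magnetisation

**From now on, assume $m^*(\beta)>0$.** For a box $B=u+\Lambda_r$, write $jB=u+\Lambda_{jr}$.

The first lemma says that a very weak wall suffices if its position is well chosen. It replaces the many-contacts argument of [GM, KN].

**Lemma 7.** *For $\delta,s_0\in(0,1)$ there is an integer $j_0$ with the following property. Let $B$ be a box, $B_j$ its $jR$-neighbourhood, and $U_j=D\setminus B_j$. Let $h$ be admissible and vanish on $B_{j_0}\subset D$. Then for some $j\le j_0$,*
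$$\tau_{U_j}(h,s_0Kw^{U_j})\ge(1-\delta)\,\tau_D(h,\mathbf 1_B).$$

*Proof.* Put $\psi_j(s)=\tau_{U_j}(h,sKw^{U_j})$. Lemma 5(ii) gives
$$\tau_D(h,\mathbf 1_B)\le\psi_0(\tfrac12)\le\psi_0(1)\le\psi_1(\tfrac12)\le\psi_1(1)\le\cdots.$$
We may assume the first term is positive.

By (P4), all functions of the form $\psi_j/\psi_j(1)$ lie in one compact family of holomorphic functions. They are nondecreasing on $(0,\infty)$, so any limit that equals $1$ at $\frac12$ is constant. Hence there is $\theta=\theta(\delta,s_0)>0$ such that $\psi_j(\frac12)\ge(1-\theta)\psi_j(1)$ implies $\psi_j(s_0)\ge(1-\delta)\psi_j(1)$.

If some $j\le j_0$ satisfies this hypothesis, we are done. Otherwise (P2) gives $\psi_{j_0}(s_0)\ge s_0(1-\theta)^{-j_0}\tau_D(h,\mathbf 1_B)$, which suffices for large $j_0$. ∎

The next lemma is where Theorem 2 is used. It says that a source which magnetises a box can replace that box.

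**Lemma 8.** *For every $\varepsilon>0$ there is $M$ such that, for every $\ell$, the following holds for all large $r$. Let $B$ be a box of radius $r$ with $3B\subset D$. Let $h$ be admissible and vanish on $3B$, and let $T\subset D\setminus3B$. If*
$$\lambda_D(\mathbf 1_{x+\Lambda_\ell},\mathbf 1_T)\ge M\quad\text{for all }x\in2B,$$
*then $\tau_D(h,\mathbf 1_T)\ge(1-\varepsilon)\tau_D(h,\mathbf 1_B)$.*

*Proof.* Fix an integer $N\ge9/\varepsilon$, put $\delta=N^{-2}$, and choose $M$ with $e^{-2M/K}\le\delta$. We work in $\mathcal S(D,h,\mathbf 1_T)$.

*Seeds.* A seed is a box $\Sigma=x+\Lambda_\ell\subset2B$. It is *open* if $|\varphi|\ge1$ on $\Sigma$ and all its nearest-neighbour edges are open. Condition on this event and on $|\varphi|$ in $\Sigma$. By (F1), Griffiths' inequality and (3), the common sign of $\Sigma$ has mean at least
$$\tau_{D\setminus\Sigma}(w^{D\setminus\Sigma},\mathbf 1_T)\ge\tanh(M/K).$$
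So an open seed is negative with conditional probability at most $\delta$.

Let $p>0$ be the probability under $\mu^+$ that a seed is open. Consider a row of $Q$ consecutive disjoint seeds, and let $X$ be the number of open ones. By mixing, we can choose $Q$ so that $X\le pQ/2$ has probability at most $\delta$ under $\mu^+$. By Lemma 4, for large $r$ every row in $2B$ satisfies $\mathbb P(X\le pQ/2)\le2\delta$ and $\mathbb EX\le2pQ$. Select an open seed of the row uniformly at random. Then
$$\mathbb P(X=0\text{ or the selected seed is negative})\le2\delta+\frac{\delta\cdot2pQ}{pQ/2}=6\delta.\tag{4}$$

*Building a wall.* Take $j$ from Lemma 7, for a constant $s_0=s_0(Q,\ell)$ specified below. Put $U=U_j$, and take $r$ large enough that $B_j\subset2B$.

For each $y\in U$ with $w^U_y>0$, fix a nearby row of seeds inside $B_j$, lying along a face. Each seed of this row has a nearest neighbour in $U$ that is joined to $y$ by a lattice path in $U$ of length at most $L=L(Q,\ell)$. Select an open seed of the row as above, and call its neighbour $x(y)$.

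Condition on $|\varphi|$ and $\omega$ inside $B_j$, and on the selections. By (F1) we may apply Theorem 2, with $o$ the probe and $A$ the set of clusters of the selected seeds. Call $y$ *served* if its row has an open seed and the selected cluster belongs to $P$. By (4), each $y$ is served with probability at least $1-6N\delta$.

Fixing the clusters in $P$ to be positive produces a field of at least $J_0$ at $x(y)$, for every served $y$. At most $|\Lambda_L|$ sites $y$ share the same $x(y)$. With $c_0=J_0/|\Lambda_L|$, we obtain
$$m^P\ge\tau_U\Big(h,\ c_0\sum_{y\text{ served}}\delta_{x(y)}\Big)\ge\tau_U\big(h,\ s_0Kw^U\mathbf 1_{\rm served}\big).$$
Here $\delta_x$ is the unit field at $x$. The first inequality is Griffiths'. For the second, interpolate linearly between the two fields. Lemma 6 gives $\operatorname{Cov}(\sigma,\varphi_{x(y)})\ge c^L\operatorname{Cov}(\sigma,\varphi_y)$, so the derivative has the required sign if $s_0=c_0c^L/(K|J|)$.

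Now average, and use (P3) and Lemma 7:
$$\tau_D(h,\mathbf 1_T)\ge(1-2/N)(1-6N\delta)(1-\delta)\,\tau_D(h,\mathbf 1_B).$$
The prefactor is at least $1-9/N\ge1-\varepsilon$. ∎

**Lemma 9.** *For all $M$ and $\kappa>0$ there is $\ell$ such that, for all large $n$, some $z$ with $|z|=n$ satisfies*
$$\lambda_{\Lambda_n}(\mathbf 1_{\Lambda_\ell},\mathbf 1_{z+\Lambda_{\kappa n}})\ge M.$$

*Proof.* Let $S_\ell$ be the average of $\varphi$ over $\Lambda_\ell$, and let $0<t\le|\Lambda_\ell|$. Apply Lemma 5(ii) with $U=\Lambda_n$, $U'=D$, $h=t\mathbf 1_{\Lambda_\ell}/|\Lambda_\ell|$ and $k\equiv\eta$. Letting $D\uparrow\mathbb Z^d$ and then $\eta\downarrow0$ gives
$$\tfrac12\log\frac{\mu^+(e^{tS_\ell})}{\mu^+(e^{-tS_\ell})}\le\lambda_{\Lambda_n}(\mathbf 1_{\Lambda_\ell},Kw^{\Lambda_n}).$$
By ergodicity, the left side tends to $tm^*$ as $\ell\to\infty$. All these limits are justified by the bound $\langle e^{\pm2tS_\ell}\rangle\le e^{tK}$ from Lemma 5(i).

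The support of $w^{\Lambda_n}$ is covered by $C(\kappa)$ boxes $z+\Lambda_{\kappa n}$ with $|z|=n$. Take $t$ large and use subadditivity (P2). ∎

**Lemma 10.** *For all $M,A$ there is $\ell$ such that the following holds for all large $n$. Suppose $|x-u|\ge2n$, and $D$ contains the $n$-neighbourhood of a lattice path from $x$ to $u$ of length at most $An$. Then*
$$\lambda_D(\mathbf 1_{x+\Lambda_\ell},\mathbf 1_{u+\Lambda_n})\ge M.$$

*Proof.* Put $n'=\lfloor n/10\rfloor$. Round the path to $x+2n'\mathbb Z^d$ and erase its loops. For any $z$ with $|z|=n'$, each step $\pm2n'e_i$ is a sum of two images of $z$ under lattice symmetries. We get points $x=x_0,\dots,x_q$, with $q\le q_0(A)$, whose increments are images of $z$. They lie within $2n'$ of the path, and satisfy $|x_q-u|\le n'$ and $|x_i-x|\ge n'$ for $i\ge1$.

Put $\kappa=3^{-q_0}/20$, and choose $\varepsilon$ with $(1-\varepsilon)^{q_0}\tanh(M+1)\ge\tanh M$. Take $\ell$ and $z$ from Lemma 9 at scale $n'$, with a threshold exceeding both $M+1$ and the one required by Lemma 8.

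Let $B^i$ be the box of radius $3^i\lceil\kappa n'\rceil$ about $x_i$, and let $h=\mathbf 1_{x+\Lambda_\ell}$. Then $\lambda_D(h,\mathbf 1_{B^1})\ge M+1$. By translation invariance and (P1), Lemma 8 applies with $B=B^i$ and $T=B^{i+1}$ for each $i\ge1$. Since $B^q\subset u+\Lambda_n$, the claim follows. ∎

Call $B=u+\Lambda_r$ *clear* if $20B\subset D$ and $h=0$ on $20B$. A *move* replaces a clear box $B$ by a box $B'=u'+\Lambda_{r'}$ with $|u-u'|\le2r$ and $r/2\le r'\le2r$.

**Proposition 11.** *For every $\varepsilon>0$ there is $r_0$ such that, for all $D$, all admissible $h$, and every move with $r\ge r_0$,*
$$\tau_D(h,\mathbf 1_{B'})\ge(1-\varepsilon)\,\tau_D(h,\mathbf 1_B).$$

*Proof.* Let $B''=B+12re_1$. Apply Lemma 8 from $B$ to $B''$, and then from $B''$ to $B'$. Lemma 10 with $n=\lfloor r/2\rfloor$ verifies its hypothesis both times. ∎

**Corollary 12.** *For every $\eta>0$ and all large $n$, we have $\langle\varphi_x\varphi_y\rangle_D\ge n^{-\eta}$ for all sites $x,y$ of any rectangle $D$ with sides in $[n,10n]$.*

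*Proof.* Take $h=\delta_x$. There are clear boxes $B,B'$ of radius $r_0$ within distance $Cr_0$ of $x$ and $y$ respectively. They are joined by at most $C\log n$ moves, with $C=C(d)$: grow the box geometrically while moving into the interior, then shrink it towards $y$.

By (P1), $\tau_D(\delta_x,\mathbf 1_B)\ge c(r_0)$. Proposition 11 and (P2) give
$$\sum_{y'\in B'}\langle\varphi_x\varphi_{y'}\rangle_D\ge c(r_0)(1-\varepsilon)^{C\log n}.$$
By Lemma 6, the sum is at most $C(r_0)\langle\varphi_x\varphi_y\rangle_D$. Take $\varepsilon$ small. ∎

## 5. A finite-size criterion

The *brick* of size $n$ is $\Pi=[1,n]\times[1,2n]\times[1,n]^{d-2}$. Its left and right faces are $\{x_1=1\}$ and $\{x_1=n\}$. Consider the following condition.

**(C)** For infinitely many $n$, we have $\lambda_\Pi(\mathbf 1_X,\mathbf 1_Y)\ge n^{1/4}$ for all subsets $X$ of the left face and $Y$ of the right face with $|X|,|Y|\ge n^{d-1-1/10}$.

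**Proposition 13.** *If (C) holds, then $m^*(\beta')>0$ for some $\beta'<\beta$.*

*Proof.* Take a large $n$ as in (C). Put
$$\gamma=\frac1{20d},\qquad\eta=\frac\gamma{10},\qquad v=\lfloor n^{1-\gamma}\rfloor,\qquad\theta=v^{-2\eta}.$$
Call a site *strong* if $|\varphi_x|\ge\theta$. In a free cube of side $v$, Corollary 12, (F2) and Cauchy–Schwarz show that any two sites are strong and connected with probability at least $2p$, where $p=cv^{-2\eta}$.

Fix $\beta'<\beta$ so close to $\beta$ that these probabilities remain at least $p$, and the finitely many inequalities in (C) hold with $n^{1/4}/2$. We now work at $\beta'$.

Call a cube of side $v$ *successful* if one of its internal clusters has at least $pv^{d-1}/4$ strong sites on each of its left and right faces. In the free measure this has probability at least $p/2$. Indeed, with that probability at least $pv^{2(d-1)}/2$ left–right pairs are strong and connected, while an unsuccessful cube has fewer such pairs. Note that $pv^{d-1}/4\ge n^{d-1-1/10}$.

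Place the bricks $\Pi+(i(n+v),jn,0,\dots,0)$ for $i+j$ even. Bricks $(i,j)$ and $(i+1,j\pm1)$ face each other across a gap of width $v$, with a cross-section of side $n$. Bricks and gaps form the sites and edges of a square lattice. We work in an arbitrarily large finite portion of it.

Each gap contains at least $n^\gamma/2$ disjoint cubes of side $v$, and $pn^\gamma\to\infty$. By (F2), the gaps containing a successful cube dominate independent bond percolation with parameter tending to $1$.

Condition on $(|\varphi|,\omega)$ in all these cubes, and choose one successful cluster in each such gap. This cluster is an Ising spin. It is coupled to each of its two bricks by at least $J_0\theta\mathbf 1_X$, for a set $X$ of the size required in (C). Split it into one copy for each brick and delete all other couplings leaving the bricks. By (F2) this only lowers connection probabilities, and it makes the bricks independent.

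Within a brick, each left cluster is connected to each right cluster with probability at least $\tanh(J_0^2\theta^2n^{1/4}/2)$, by (P2). This tends to $1$.

So for large $n$ we dominate a site–bond percolation on $\mathbb Z^2$ with both parameters close to $1$. Arbitrarily distant gaps are then connected with probability at least $1/2$. Gaps have a fixed size, so (F3) applies. ∎

## 6. Dimensions $d\ge3$

We prove (C) for both models. We apply the differential inequality of Lebowitz and Pfister [LP] on the surface of the brick only.

Let $\Gamma$ be the union of the left face, the right face and the face $\{x_2=2n\}$. With its nearest-neighbour edges, $\Gamma$ unfolds to a $(d-1)$-dimensional grid with sides between $n$ and $5n$. Multiply the couplings of these edges, and the fields $\mathbf 1_X$ and $\mathbf 1_Y$, by $t\in[\frac12,1]$. Let $\lambda(t)$ be the resulting effective coupling. Let $m^\pm$ be the magnetisations in the fields $t(\mathbf 1_X\pm\mathbf 1_Y)$, and put $u=m^-/m^+\in[-1,1]$.

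Fix $z\in X$. Griffiths' inequalities and the exponential moment bound give $m^+_x\ge m_x(\delta_z/2)\ge c\langle\varphi_x\varphi_z\rangle$. Apply Corollary 12 to the interior of the brick, and Lemma 6 for the steps to the surface. For every $\eta>0$ and large $n$, we get $m^+_x\ge n^{-\eta}$, uniformly in $x$ and $t$. By (1),
$$\lambda'(t)\ge cn^{-2\eta}E,\qquad E=\sum_{xy\subset\Gamma}|u_x-u_y|+\sum_{x\in X}(1-u_x)+\sum_{y\in Y}(1+u_y),$$
where the first sum is over the edges of the grid.

Join each pair of sites of the grid by changing one coordinate at a time. Each edge is used by at most $Cn^d$ pairs, so
$$2|X||Y|\le\sum_{x\in X,\,y\in Y}\big[(1-u_x)+|u_x-u_y|+(1+u_y)\big]\le Cn^dE.$$
Integrating over $t$ gives $\lambda_\Pi(\mathbf 1_X,\mathbf 1_Y)\ge cn^{d-2-1/5-2\eta}$. For $d\ge3$ this proves (C), and hence Theorem 1 in these dimensions.

## 7. Finite-range Ising models in dimension two

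In this section $d=2$ and the spins are Ising. The interaction graph need not be planar. As in [ADTW], we use the fact that clusters which cross have a chance to merge.

### 7.1 A crossing inequality

Let $\operatorname{dist}_D$ be the distance along lattice paths in $D$.

**Lemma 14.** *Let $h,b,k_1,k_2\ge0$. Suppose that $k=k_1+k_2$ is admissible, and that its nonzero values are at least the smallest nonzero coupling. Suppose also that:*

- *any two sites of $D$ with $J_{xy}>0$ satisfy $\operatorname{dist}_D(x,y)\le4R$;*
- *every $J$-path in $D$ from $\operatorname{supp}k_1$ to $\operatorname{supp}k_2$ is within $\operatorname{dist}_D$-distance $4R$ of every $J$-path in $D$ from $\operatorname{supp}h$ to $\operatorname{supp}b$.*

*Then*
$$\tau_D(h,k+b)-\tau_D(h,k)\le Ce^{-c\lambda_D(k_1,k_2)}.$$

*Proof.* Let $G_0$ consist of $D$, the probe $o$ attached by $h$, and a ghost $\mathfrak g$ attached by $k$. Let $G$ have additional ghost edges with couplings $b$. Take independent random currents: $\mathbf n_1$ on $G$ with sources $\{o,\mathfrak g\}$, and $\mathbf n_2$ on $G_0$ without sources. Connections below use only edges of $G_0$ on which $\mathbf n_1+\mathbf n_2>0$. Let $\mathcal C$ be the cluster of $o$, and let $S=\{\mathfrak g\notin\mathcal C\}$.

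The switching lemma for nested graphs [ADS, Lemma 2.2] gives
$$\tau_D(h,k+b)-\tau_D(h,k)=\sum_{V\not\ni\mathfrak g}W(V),\tag{5}$$
where
$$W(V)=\tau_D(h,k+b)\,\mathbb P(\mathcal C=V)=v(V)\frac{Z_{G\setminus V}Z_{G_0\setminus V}}{Z_GZ_{G_0}}.$$
The factor $v(V)\ge0$ is the total weight of the currents on edges touching $V$, and it does not depend on $k$. On $S$, given $\mathcal C$ and these currents, the remaining currents are independent and sourceless.

Write $\lambda=\lambda_D(k_1,k_2)$ and $\lambda_V=\lambda_{D\setminus V}(k_1,k_2)$. We claim that
$$\sum_VW(V)e^{2(\lambda-\lambda_V)}\le2,\qquad\sum_VW(V)e^{c\lambda_V}\le C.\tag{6}$$
The lemma follows by splitting (5) according to whether $\lambda_V\le\lambda/2$.

*First bound.* Identity (5), in its partition-function form, is algebraic. It therefore remains true with $k_1-k_2$ in place of $k$, and its left side is then at most $2$. By (P1), this replacement multiplies $Z_{G_0\setminus V}/Z_{G_0}$ by at least $e^{2(\lambda-\lambda_V)}$, and $Z_{G\setminus V}/Z_G$ by at least $1$.

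*Second bound.* Consider the component of $o$ formed by the edges of $G_0$ on which $\mathbf n_1$ is odd. If it avoids $\mathfrak g$, as it does on $S$, then it contains a $J$-path $\gamma$ from $\operatorname{supp}h$ to $\operatorname{supp}b$. Choose $\gamma$ by a fixed rule from this component. Let $\mathcal N$ be its $8R$-neighbourhood for $\operatorname{dist}_D$, and let $N$ be the number of sites of $\mathcal N$ connected to $\mathfrak g$.

Condition on all parities of both currents. This fixes $\gamma$. The edges are then open independently, and each nearest-neighbour edge is open with probability at least $c$. Partition $\mathcal N$ into lattice-connected cells of bounded size, each meeting $\gamma$. Explore the cluster of $\mathfrak g$ one site at a time. When it first enters a cell, no edge inside that cell has been examined. With conditional probability at least $c$ all nearest-neighbour edges of the cell are open, and then $S$ fails. Hence $\mathbb E[\mathbf 1_Se^{cN}]\le C$.

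Next condition on $\mathcal C=V\not\ni\mathfrak g$ and on the currents touching $V$. This also fixes $\gamma$. Let $m_x$ be the magnetisation in $D\setminus V$ with field $k$. By switching, $x$ is connected to $\mathfrak g$ with conditional probability at least $m_x^2$. By Jensen's inequality, it remains to show
$$\lambda_V\le C\sum_{x\in\mathcal N\setminus V}m_x^2.\tag{7}$$

For this we interpolate as in [BLP]. Multiply by $s\in[0,1]$ all couplings and fields touching the $4R$-neighbourhood of $\gamma$. At $s=0$ the effective coupling of $k_1$ and $k_2$ vanishes, by the crossing hypothesis. By (2), the correlation of an edge $xy$ in the field $k_1+k_2$ exceeds that in the field $k_1-k_2$ by at most $2m_xm_y$. So the derivative in $s$ is at most $\sum J_{xy}m_xm_y+\sum k_x$, with sums over the affected edges and sites. Wherever $k_x>0$ we have $m_x\ge c$, so $k_x\le Cm_x^2$. This proves (7). ∎

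### 7.2 Long corridors

For $n>R$, consider the U-shaped domain
$$U_n=\big([-2n,3n]\times[-3n,3n]\big)\setminus\big([0,3n]\times[-n,n]\big).$$
Plus spins on $[n,3n]\times[-n,n]$ exert a field $k_1$ on its upper arm and $k_2$ on its lower arm. Put $F(n)=\lambda_{U_n}(k_1,k_2)$.

An *$n$-route* is a path $\pi$ made of at most five axis-parallel segments, each of length at least $1000n$, with nonconsecutive segments at least $1000n$ apart. Its *corridor* $D(\pi)$ is its $100n$-neighbourhood, cut off squarely at both endpoints. Let $D_-$ be the first $400n$ of the corridor. Let $B_-$ and $B_+$ be the boxes of radius $n$ centred on $\pi$ at distance $200n$ from its initial and final endpoints.

**Lemma 15.** *For large $n$, if $h$ is admissible and supported within distance $R$ of the initial end of the corridor, then*
$$\tau_{D(\pi)}(h,\mathbf 1_{B_+})\ge c\,\tau_{D_-}(h,\mathbf 1_{B_-})-\mathrm{err},\qquad\mathrm{err}=C\frac{|\pi|}{n}e^{-cF(n)}.$$

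*Proof.* We treat the segments in order. For each one, the source is initially a box of radius $n$, centred $200n$ along the segment. Cut the corridor squarely at the end of that segment, or at the centre of $B_+$ for the last segment.

Choose coordinates in which the segment lies on the horizontal axis and the cut is at $x_1=L$. Fix to $+1$ all spins in the rod $[p,L]\times[-n,n]$ that begins with the source box. This increases $\tau$.

Write the field of the rod as $b+k_1+k_2$. Here $b$ comes from its first $n$ columns, and $k_1,k_2$ come from the rest, acting above and below. The remaining domain is a simply connected polygon. The fields $h,k_1,b,k_2$ are supported along four boundary arcs, in this cyclic order. Each step of a $J$-path can be replaced by a lattice path of length at most $2R$, and each endpoint is within $2R$ of its arc. By planarity, Lemma 14 applies.

As long as $p+3n\le L$, the effective coupling of $k_1$ and $k_2$ is at least $F(n)$. We can therefore shorten the rod by $n$ at an additive cost $Ce^{-cF(n)}$. Repeat until the rod has length less than $3n$.

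Its field is now at most $H$ times the indicator of the box of radius $4n$ about the cut point. Restore the corridor up to the next cut, or entirely after the last segment. That box is then clear. By (P2) and a bounded number of moves, we can transfer the source to the starting box of the next segment, or to $B_+$, at the cost of a constant factor. ∎

We need two consequences.

**(a) Wall to wall.** Suppose $\pi$ remains an $n$-route when prolonged by $400n$ at both ends. Let $h,k$ be the fields exerted on $D(\pi)$ by plus spins in the two added pieces. Then
$$\tau_{D(\pi)}(h,k)\ge c-\mathrm{err}.$$
Indeed, Lemma 10, applied from a small box in the initial added piece, gives $\tau_{D_-}(h,\mathbf 1_{B_-})\ge\frac12$ by Griffiths' inequality. Apply Lemma 15 to the route prolonged at its final end, and then fix the spins in that added piece. If $|\pi|/n$ is bounded, Lemma 10 alone shows that $\lambda_{D(\pi)}(h,k)\to\infty$ as $n\to\infty$.

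**(b) Point to point.** If $n$ is large and $\mathrm{err}\le1/n$, the endpoints $x,y$ of $\pi$ satisfy
$$\tau_{D(\pi)}(\delta_x,\delta_y)\ge n^{-1/2}.$$
Indeed, as in Corollary 12, passing from $x$ to $B_-$ and from $B_+$ to $y$ costs only a factor $n^{-o(1)}$. For Ising spins, $\tau(\delta_x,\delta_y)=\tanh^2(1)\langle\varphi_x\varphi_y\rangle$.

### 7.3 Proof of (C)

If $N/n\ge C$, then $U_N$ contains $cN/n$ disjoint nested corridors of $n$-routes. Each has five segments and length at most $20N$, and runs around the slot from its upper wall to its lower wall.

Taking $N/n$ bounded in (a) shows that $F(N)\to\infty$. Then (a) and (P1) give, for large $n$,
$$F(N)\ge cN/n\qquad\text{whenever}\quad C\le N/n\le e^{cF(n)}.$$
Start from a large $n_0$, and put $F_j=F(n_j)$ and $n_{j+1}=n_j\lfloor e^{cF_j}\rfloor$. Then $F_{j+1}\ge cn_{j+1}/n_j\ge2F_j^2/c$, so
$$\frac{n_{j+1}}{F_{j+1}^2}\le\frac{n_j}{cF_{j+1}}\le\frac12\,\frac{n_j}{F_j^2}.$$
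Hence $F(n)\ge\sqrt n$ for infinitely many $n$.

Take such an $n$ and the brick of size $N=n^4$. Let $X,Y$ be as in (C), so that $|X|,|Y|\ge n^{3.6}$. From each set choose $2n^2+1$ sites that are at least $2000n$ from one another and from the top and bottom of the brick. By symmetry, assume that the median height chosen in $X$ is at most the one chosen in $Y$.

Join the $n^2$ lowest chosen sites of $X$, in order, to the $n^2$ highest chosen sites of $Y$. Use horizontal–vertical–horizontal routes, with higher routes turning earlier and vertical segments $2000n$ apart. The corridors are disjoint, and $\mathrm{err}\le Cn^3e^{-c\sqrt n}\le1/n$. By (b) and (P1),
$$\lambda_\Pi(\mathbf 1_X,\mathbf 1_Y)\ge n^{3/2}\ge N^{1/4}.$$
This proves (C) and completes case 1 of Theorem 1.

## 8. The nearest-neighbour $\varphi^4$ model on $\mathbb Z^2$

Here open crossings serve as walls. We first check that the spins on a crossing are not too small.

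**Lemma 16.** *For every $\varepsilon>0$ there is $\theta\in(0,1)$ with the following property, in any finite domain with zero field. Condition on $\omega$ and on the indicators $\mathbf 1_{|\varphi_y|\ge\theta}$ for $y$ in any set not containing $x$. Then $|\varphi_x|<\theta$ has conditional probability at most $\varepsilon$.*

*Proof.* Write $\xi=|\varphi|$. Given $\omega$, its law is proportional to
$$\prod_{yz\text{ open}}\sinh(J_0\xi_y\xi_z)\prod_{yz\text{ closed}}e^{-J_0\xi_y\xi_z}\prod_yd\rho(\xi_y).$$
Put $s_y=J_0\sum_{z\sim y}\xi_z$. The logarithmic derivative in $\xi_y$ of the edge factors lies in $[-s_y,\ s_y+4/\xi_y]$.

So, given the other moduli and the indicators, $\xi_y$ is dominated by the law proportional to $\mathbf 1_{t\ge1}t^4e^{s_yt}d\rho(t)$. That law has mean at most $C+s_y/(8J_0)$. Taking expectations and maximising over $y$ shows that all conditional means of the $\xi_y$ are at most $2C$.

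Thus $s_x$ is uniformly tight. Given the other moduli, $\xi_x$ dominates the law proportional to $\mathbf 1_{t>0}e^{-s_xt}d\rho(t)$, and the claim follows. ∎

Let $p(n)>0$ be the probability, in the free measure on $\Lambda_{3n}$, that $\Lambda_n$ has an open top–bottom crossing. Let $q(n)$ be the probability, in the same measure, that $[-n,n]\times[-n/10,n/10]$ has an open left–right crossing. By symmetry, $q(n)\le p(n)$.

**A recursion.** Fix an integer $Q\ge1$, put $N=100Qn$, and work in $\Lambda_{3N}$. Consider the squares
$$\Sigma_i^\pm=(\pm2N,7ni)+\Lambda_n,\qquad1\le i\le Q.$$
Their threefold enlargements are disjoint. By (F2), with probability at least $1-2(1-p(n))^Q$, some square on each side has a top–bottom crossing. Let $i^\pm$ be the first such indices. Let $\gamma^-$ be the leftmost crossing of $\Sigma^-_{i^-}$, and $\gamma^+$ the rightmost crossing of $\Sigma^+_{i^+}$.

Let $\Omega=[-2N+2n,2N-2n]\times[-N/10,N/10]$. Form $D$ by attaching to $\Omega$ two horizontal strips of height $2n$, which pass through the chosen squares and end at $x_1=\pm(2N+6n)$. Let $B^\pm=(\pm(2N+4n),7ni^\pm)+\Lambda_n$ be boxes behind the crossings.

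Let $\lambda_*$ be the minimum of $\lambda_D(\mathbf 1_{B^-},\mathbf 1_{B^+})$ over the possible indices $i^\pm$. Then
$$\lambda_*\ge cQ^{-1/2}\quad\text{for all }Q\text{ and }n\ge n_0,\qquad\lambda_*\xrightarrow[n\to\infty]{}\infty\quad\text{for fixed }Q.\tag{8}$$
The second assertion is Lemma 10. For the first, use Lemma 10 to reach a clear box of radius $\lfloor n/100\rfloor$ in the left strip. Then use $C(1+\log Q)$ moves to reach a box inside $B^+$, and apply Proposition 11 with a small $\varepsilon$.

Let $U$ be the component of $D\setminus(\gamma^-\cup\gamma^+)$ containing $\Omega$. For $G\subset\gamma^\pm$, let $w_G$ be the field exerted on $U$ by spins equal to $1$ on $G$. The crossings separate $U$ from $B^\pm$, so two applications of (3) give
$$\lambda_U(w_{\gamma^-},w_{\gamma^+})\ge\lambda_*/K^2.$$

Let $G^\pm=\{y\in\gamma^\pm:|\varphi_y|\ge\theta\}$, with $\theta=\theta(\varepsilon)$ from Lemma 16. Apply (P3) to $G^+$ given $(\omega,G^-)$, and then to $G^-$ given $\omega$. This gives
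$$\mathbb E[\lambda_U(w_{G^-},w_{G^+})\mid\omega]\ge(1-\varepsilon)^2\lambda_U(w_{\gamma^-},w_{\gamma^+}).$$
The random variable on the left never exceeds $\lambda_U(w_{\gamma^-},w_{\gamma^+})$. So it is at least $\lambda_*/(2K^2)$ with conditional probability at least $1-4\varepsilon$.

The event specifying $i^\pm$ and $\gamma^\pm$ depends only on edges with no endpoint in $U$. Condition on all such edges and on $|\varphi|$ outside $U$. By (F1) and (F2), the two crossings are joined through $U$ with probability at least $\tau_U(\theta w_{G^-},\theta w_{G^+})$. Such a connection crosses the rectangle defining $q(N)$. Therefore
$$p(N)\ge q(N)\ge\big(1-2(1-p(n))^Q\big)(1-4\varepsilon)\tanh\frac{\theta^2\lambda_*}{2K^2}.\tag{9}$$

**Conclusion.** First take $\varepsilon=1/8$ and $Q=\lceil2/p(n)\rceil$. By (8) and (9), $p(N)\ge c\sqrt{p(n)}$. Iterating gives $\limsup_np(n)>0$.

Next take $\varepsilon$ small and $Q$ large but fixed, and let $n\to\infty$ along a sequence on which $p(n)$ is bounded below. The second part of (8) then gives $\limsup_Nq(N)=1$.

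Thus, for any $\delta>0$, there are an even $N$ and a $\beta'<\beta$ such that $q(N)>1-\delta$ at $\beta'$. Call a site of $(N/2)\mathbb Z^2$ *good* if the horizontal and vertical $2N\times N/5$ rectangles centred there are both crossed lengthwise. The crossings of neighbouring good sites are connected.

By (F2), any $j$ sites whose boxes of radius $3N$ are disjoint are all bad with probability at most $(2\delta)^j$. For small $\delta$, the Peierls argument connects arbitrarily distant sites by good sites with probability at least $1/2$, in a large enough domain. By (F3), $m^*(\beta')>0$. This proves case 3 and completes the proof of Theorem 1. ∎

## References

[ADS] M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, *Comm. Math. Phys.* 334 (2015).

[ADTW] M. Aizenman, H. Duminil-Copin, V. Tassion, S. Warzel, Emergent planarity in two-dimensional Ising models with finite-range interactions, *Invent. Math.* 216 (2019).

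[AF] M. Aizenman, R. Fernández, On the critical behavior of the magnetization in high-dimensional Ising models, *J. Stat. Phys.* 44 (1986).

[BLP] J. Bricmont, J. Lebowitz, C. Pfister, On the surface tension of lattice systems, *Ann. New York Acad. Sci.* 337 (1980).

[DMPS] H. Duminil-Copin, A. Markar, R. Panis, G. Slade, A random walk approach to high-dimensional critical phenomena, arXiv:2605.21438.

[EMN] R. Ellis, J. Monroe, C. Newman, The GHS and other correlation inequalities for a class of even ferromagnets, *Comm. Math. Phys.* 46 (1976).

[G] J.-B. Gouéré, On the proof of the Kozma–Nitzan conjecture, arXiv:2610.30063.

[GM] G. Grimmett, J. Marstrand, The supercritical phase of percolation is well behaved, *Proc. Roy. Soc. London A* 430 (1990).

[GPPS] T. Gunaratnam, C. Panagiotis, R. Panis, F. Severo, Random tangled currents for $\varphi^4$: translation invariant Gibbs measures and continuity of the phase transition, arXiv:2211.00319.

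[JLS] J. Jiang, S. Lang, Y. Sun, A connection inequality for the random-cluster model, arXiv:2610.26419.

[KN] G. Kozma, S. Nitzan, A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality, preprint (2024).

[L] J. Lebowitz, Coexistence of phases in Ising ferromagnets, *J. Stat. Phys.* 16 (1977).

[LP] J. Lebowitz, C. Pfister, Surface tension and phase coexistence, *Phys. Rev. Lett.* 46 (1981).

[P] Y. R. Pei, Polynomial one-arm decay for the critical Ising model in dimension three, arXiv:2612.12311.

[R] A. Raoufi, Translation-invariant Gibbs states of the Ising model: general setting, *Ann. Probab.* 48 (2020).

[S] A. Sakai, Lace expansion for the Ising model, *Comm. Math. Phys.* 272 (2007); Application of the lace expansion to the $\varphi^4$ model, *Comm. Math. Phys.* 336 (2015).

[SG] B. Simon, R. Griffiths, The $(\varphi^4)_2$ field theory as a classical Ising model, *Comm. Math. Phys.* 33 (1973).

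[Y] C. N. Yang, The spontaneous magnetization of a two-dimensional Ising model, *Phys. Rev.* 85 (1952).
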